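\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}

\title{Global $W^{2,p}$ regularity for optimal transport potentials\\ with piecewise continuous densities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that density jumps across a polyhedral mesh, however large, cause no loss of H\"older or Sobolev exponent in quadratic optimal transport. Let the source and target be arbitrary bounded convex domains in $\R^n$, and let both densities be bounded away from zero and piecewise continuous on finite polyhedral partitions. Then the two potentials belong to $C^{1,\theta}$ and $W^{2,p}$ up to the boundary for all $\theta<1$ and $p<\infty$. The estimates are independent of the angles and distances between the interfaces, and they persist under small $C^{1,\alpha}$ bending. The proof uses the dissipation in the Collins--Tong monotonicity formula to control the second moments of sections, together with a bound for the error that an interface produces over all scales. Two examples show that the map need not be Lipschitz and that the theorem fails for general analytic interfaces.
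\end{abstract}

\section{Introduction}

The subject of this paper is the optimal transport map between two discontinuous densities, such as two histograms or two pixel images. For continuous positive densities on convex domains, the potential lies in $W^{2,p}$ for every finite $p$. For densities that are only bounded between positive constants, the admissible exponent tends to $1$ as the ratio of the bounds grows. We determine on which side the piecewise continuous densities fall.

Finitely many hyperplanes divide a convex domain into open sets, which we call \textbf{cells}. A function $f$ is \textbf{piecewise continuous with modulus $\omega$} if $|f(x)-f(z)|\leqslant\omega(|x-z|)$ whenever $x,z$ lie in the same cell. Here $\omega$ is nondecreasing and $\omega(0+)=0$. Every finite polyhedral partition has a refinement of this form. Let $T=Du$ be the optimal map for the quadratic cost from $f\dif x$ on $\Omega$ to $g\dif y$ on $\Omega^*$, and let $Dv$ be its inverse.

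\begin{theorem}\label{thm:main}
Let $n\geqslant2$. Let $\Omega,\Omega^*\subset\R^n$ be convex domains of diameter at most $R$, each containing a ball of radius $1/R$. Let $f,g$ have the same mass and satisfy
\[
\Lambda^{-1}\leqslant f,g\leqslant\Lambda .
\]
Assume that each density is piecewise continuous with modulus $\omega$ with respect to its own family of $N$ hyperplanes.
\begin{enumerate}
\item[(a)] For all $0<\theta<1$ and $1\leqslant p<\infty$,
\[
u\in C^{1,\theta}(\overline\Omega)\cap W^{2,p}(\Omega),\qquad
v\in C^{1,\theta}(\overline{\Omega^*})\cap W^{2,p}(\Omega^*).
\]
The quantities $[Du]_{C^{0,\theta}}$, $\|D^2u\|_{L^p}$ and their analogues for $v$ are bounded in terms of $n,R,\Lambda,N,\omega,\theta,p$ only.
\item[(b)] If $\int_0^1\omega(r)\dif r/r<\infty$, in particular if the densities are piecewise constant, then
\[
|T(x)-T(z)|\leqslant C|x-z|\exp\Big(C\sqrt{\big|\log|x-z|\big|}\Big),\qquad C=C(n,R,\Lambda,N,\omega).
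\]
\item[(c)] For $0<\alpha\leqslant1$ there is $\varepsilon_0=\varepsilon_0(n,R,\Lambda,N,\omega,\alpha)>0$ with the following property. Statements (a) and (b) remain true, with constants depending also on $\alpha$, if the hyperplanes are replaced by hypersurfaces $\{F=0\}$ with $|DF|\geqslant1$ and $[DF]_{C^{0,\alpha}(\R^n)}\leqslant\varepsilon_0$.
\end{enumerate}
\end{theorem}

In (c), a cell is a subset of the domain on which each defining function has a prescribed nonzero sign. The jumps are not assumed to be small, and the cells may be arbitrarily thin. The same proof extends Caffarelli's interior $W^{2,p}$ estimate to piecewise continuous right-hand sides; see Theorem~\ref{thm:interior}.

The proof has three steps. We first write the monotonicity formula of Collins and Tong \cite{CT} as an identity in which each interface contributes a flux term. A hyperplane through the base point has zero flux, whatever the size of the jump. We then apply the same computation to second moments. This shows that the shape of a section changes at a rate controlled by the dissipation and the flux.

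The last step bounds the total flux of an interface that misses the base point. Such an interface matters only while its distance from the base point is comparable to the width of the section. Near a nonsmooth boundary this may last for many scales, because the section may be thin. We bound the number of these scales by the error accumulated at larger scales, and conclude by induction on the interfaces.

Section~\ref{sec:examples} shows that $\theta=1$ is false for a planar checkerboard, and that the smallness condition in (c) cannot be removed. We have not tried to optimize the dependence on $N$.

\medskip
\noindent\textbf{Use of AI.} The proofs and the text were produced by an AI model.

\section{Optimal transport with rough densities}

By Brenier's theorem \cite{Br}, the optimal map is the gradient of a convex function. For convex domains and densities bounded between positive constants, Caffarelli \cite{C92a,C92b} proved that $u$ is a strictly convex Alexandrov solution of
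\begin{equation}\label{eq:MA}
\det D^2u=\frac{f(x)}{g(Du)}\quad\text{in }\Omega,\qquad Du(\Omega)=\Omega^*,
\end{equation}
and that $u\in C^{1,\delta}(\overline\Omega)$ for some small $\delta>0$.

Estimates with arbitrary exponents go back to Caffarelli's interior theorem \cite{C90}. It gives $W^{2,p}$ regularity when the oscillation of the right-hand side is small in terms of $p$. Huang \cite{Hu} extended it to data of vanishing mean oscillation type. Global estimates for \eqref{eq:MA} were obtained by Chen, Liu, and Wang \cite{CLW21} for continuous densities on $C^{1,1}$ convex domains, and by Savin and Yu \cite{SY} for constant densities on planar convex domains. Collins and Tong \cite{CT} treated Dini continuous densities on all convex domains. Chen, Li, and Wang \cite{CLW26} then removed the Dini condition. Their theorem is the case $N=0$ of Theorem~\ref{thm:main}(a).

When the oscillation is large, the general result is $W^{2,1+\epsilon}$ regularity. It is due to De Philippis, Figalli, and Savin \cite{DF,DFS} and Schmidt \cite{Sc} in the interior, and to Savin and Yu \cite{SY2} up to the boundary. Wang's examples \cite{Wa} show that $\delta$ and $\epsilon$ must tend to zero as $\Lambda\to\infty$. For recent work on the optimal exponent, see \cite{LYYZ,Sharp}. Better regularity is known for special structures in the plane: Mooney and Sen \cite{MS} prove $C^{1,1}$ estimates when a rough right-hand side depends only on $u$, or only on one coordinate. These results leave open the case of intersecting interfaces. To our knowledge, Theorem~\ref{thm:main}(a) is new even for a two-valued checkerboard in the plane.

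The linear equation $\operatorname{div}(aDw)=0$ behaves differently. Li and Vogelius \cite{LV} proved gradient bounds independent of the distance between smooth inclusions. Where interfaces cross, however, Kellogg's checkerboard solutions \cite{Ke} have H\"older exponents that tend to zero with the contrast.

Our main tool is the monotonicity formula of \cite{CT}. It is related to an earlier formula of Yuan \cite{Yu}, and to the description of the transport graph as a maximal submanifold by Kim, McCann, and Warren \cite{KMW}. We derive it by adding a source identity to a target identity, and we treat the continuous part of the density by integration along rays, as in \cite[Section 3]{CLW26}. In \cite{CT,CLW26}, regularity is deduced from the formula by blow-up arguments. Here Sections~\ref{sec:step2} and~\ref{sec:step3} take their place.

\section{Sections and normalization}

We prove the three parts of Theorem~\ref{thm:main} together. An \textbf{interface} is a set $\Gamma=\{F=0\}$ with $|DF|\geqslant1$ and $[DF]_{C^{0,\alpha}(\R^n)}\leqslant\varepsilon$. Hyperplanes correspond to $\varepsilon=0$, in which case we take $\alpha=1$. We may assume $\omega\leqslant\Lambda$. Unless stated otherwise, $c,C,\delta$ are positive constants depending only on $n,R,\Lambda,N,\alpha$. The symbols $O(\cdot)$ and $\approx$ refer to such constants. A star marks the target version of an object, and each statement about the source has a target version.

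\subsection{Normalization at a base point}

By \cite{C92a,C92b}, $T$ is a homeomorphism of $\overline\Omega$ onto $\overline{\Omega^*}$. By \cite{DF}, $u$ and $v$ are in $W^{2,1}_{\mathrm{loc}}$. The maps $T$ and $T^{-1}$ preserve null sets and are differentiable almost everywhere, so
\begin{equation}\label{eq:inverse}
D^2v(T(x))=(D^2u(x))^{-1}\quad\text{for a.e. }x\in\Omega .
\end{equation}

\begin{definition}
Fix $x_0\in\Omega$. Translate both domains and adjust the potentials so that $x_0=0$, $T(0)=0$ and $u(0)=v(0)=0$. Put $\dif\mu=f\dif x$ and
\[
\varphi(x):=x\cdot Du(x),\qquad S_t:=\{x\in\Omega:u(x)<t\},\qquad D_t:=\{x\in\Omega:\varphi(x)<t\}.
\]
For $a\in\R^n\setminus\{0\}$, the \textbf{width} of $S_t$ is $W_a(t):=\sup_{x,z\in S_t}a\cdot(x-z)$.
\end{definition}

Then $u,v\geqslant0$, $\varphi^*\circ T=\varphi$, and $T(D_t)=D_t^*$. The function $\varphi$ is nonnegative and nondecreasing on rays from the origin, so $D_t$ is star-shaped. All estimates below are uniform in $x_0$.

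\subsection{Volumes and widths}

We need three facts about centered sections. They come from \cite{C92b,C96,JS} and are stated in \cite[Propositions 2.3 and 2.4]{CT}. Extend $u$ to $\R^n$ as the supremum of its tangent planes. Let $S^c_t=\{x\in\R^n:u(x)\leqslant \xi\cdot x+t\}$, where $\xi$ is chosen so that this set has barycenter $0$. With constants depending only on $n$ and $\Lambda$,
\begin{equation}\label{eq:centered}
S_t\subset S^c_{C_0t},\qquad S^c_{c_0t}\subset\tfrac12S^c_t,\qquad |S^c_t|\,|Du(S^c_t)|\leqslant Ct^n .
\end{equation}

\begin{lemma}\label{lem:sections}
For $0<s\leqslant t\leqslant1$:
\begin{enumerate}
\item[(i)] $\frac stS_t\subset S_s$ and $\frac14S_t\subset D_{t/2}\subset D_t\subset S_t$;
\item[(ii)] $|S_t|\leqslant Ct^{n/2}$ and $|S_1|\geqslant c$;
\item[(iii)] $W_a(s)\leqslant C(s/t)^\delta\,t^n|S_t|^{-2}\,W_a(t)$ for every $a$;
\item[(iv)] $\diam S_t\leqslant Ct^\delta$.
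\end{enumerate}
\end{lemma}

\begin{proof}
Convexity gives the first inclusion in (i). It also gives $u\leqslant\varphi$, and $\varphi(x)\leqslant u(2x)$ when $2x\in\Omega$. The other inclusions follow.

For (ii), let $z+AB_1\subset S_t\subset z+nAB_1$ be given by John's lemma. Since $0\leqslant u<t$ on $S_t$, we have $|A^\top Du|\leqslant2t$ on $z+\frac12AB_1$. Comparing the mass of this ellipsoid with that of its image gives $\det A\leqslant Ct^n/\det A$. Also $u\leqslant R^2$ on $\Omega$, so $c\,\Omega\subset S_1$.

For (iii), put $K=S^c_{C_0t}$ and choose $k\geqslant0$ with $c_0^{k+1}t<s\leqslant c_0^kt$. By \eqref{eq:centered},
\[
S_s\subset S_{c_0^kt}\subset2^{-k}K\subset C(s/t)^\delta K,
\qquad |K|\leqslant\frac{Ct^n}{|T(S_t)|}\leqslant\frac{Ct^n}{|S_t|}.
\]
Since $S_t\subset K$, the width of $K$ with respect to $a$ is at most $CW_a(t)|K|/|S_t|$. Indeed, this inequality is affine invariant, and if $B_1\subset K\subset B_n$ and $|a|=1$, it follows from $|S_t|\leqslant CW_a(t)$. This proves (iii). Taking $t=1$ in (iii) and using (ii) gives (iv).
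\end{proof}

\section{Step 1 for the section estimates: monotonicity with jumps}\label{sec:step1}

\subsection{A radial identity}

Let $q$ be either the constant $1$ or the function $(a\cdot x)^2$, and let $k\in\{0,2\}$ be its degree. Define
\[
I_q(t):=\int_\Omega(t-\varphi)_+\,q\dif\mu,\qquad \bar q(t):=\sup_{S_t}q,\qquad I:=I_1,\qquad\chi(t):=\frac{I(t)}{t^{n/2+1}}.
\]
Note that $I^*=I$. The function $I_q$ is Lipschitz, and for almost every $t$,
\begin{equation}\label{eq:Iprime}
\int_{D_t}q\varphi\dif\mu=tI_q'-I_q .
\end{equation}
For a bounded open convex set $S$ we have $\int_Sq\geqslant c|S|\sup_Sq$, by John's lemma and the equivalence of norms on affine functions. Since $t-\varphi\geqslant t/2$ on $\frac14S_t$, Lemma~\ref{lem:sections} gives, for $t\leqslant1$,
\begin{equation}\label{eq:comparable}
I\approx t|S_t|\approx t\mu(D_t),\qquad I_q\approx\bar q\,I,\qquad\chi\leqslant C,\qquad\chi(1)\geqslant c .
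\end{equation}

The \textbf{flux} of a source interface $\Gamma$ with unit normal $\nu$ is
\[
J_\Gamma(t):=\frac1{|S_t|}\int_{\Gamma\cap S_t}|x\cdot\nu|\dif\cH^{n-1}.
\]
The flux of a target interface is defined using $S_t^*$. We collect all the errors in
\[
\cE(t):=\omega(\diam S_t)+\omega(\diam S_t^*)+\sum_\Gamma J_\Gamma(t),
\]
where the sum runs over all $2N$ interfaces. Finally, put $Q(x):=D^2u(x)x\cdot x$, so that $x\cdot D\varphi=\varphi+Q$ almost everywhere.

\begin{lemma}\label{lem:radial}
For $0<t\leqslant1$,
\begin{equation}\label{eq:radial}
\int_{D_t}q\,(\varphi+Q)\dif\mu=(n+k)I_q-P_q+O(\bar q\,I\cE),
\end{equation}
where the boundary terms $P_q(t)$ satisfy $0\leqslant P_q\leqslant\bar qP_1$.
\end{lemma}

\begin{proof}
Fix $t$. On each cell meeting $D_t$, let $f_0$ be the infimum of $f$ over the part of that cell in $D_t$. Then $|f-f_0|\leqslant\omega(\diam S_t)$ almost everywhere in $D_t$.

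For $\vartheta\in\mathbb S^{n-1}$, let $\rho=\rho(\vartheta)$ be the radial function of $D_t$, and put $\psi(r)=t-\varphi(r\vartheta)$. On $[0,\rho]$ the function $\psi$ is continuous and nonincreasing, with values in $[0,t]$. Since $\varphi\in W^{1,1}_{\mathrm{loc}}(\Omega)$, for almost every $\vartheta$ it is absolutely continuous, with $-r\psi'=\varphi+Q$.

Apply Sard's theorem to the radial projection of $\Gamma\setminus\{0\}$ to the sphere. It shows that almost every ray crosses the interfaces transversally, so the crossing radii $r_i\in(0,\rho)$ can accumulate only at $0$. The projection has Jacobian $|x\cdot\nu|/|x|^n$. Hence
\begin{equation}\label{eq:crossings}
\int_{\mathbb S^{n-1}}\sum_ir_i^n\dif\vartheta\leqslant|S_t|\sum_\Gamma J_\Gamma(t).
\end{equation}
On such a ray, $f_0$ is constant between crossings. Let $[f_0]_i$ be its jump at $r_i$. Integration by parts gives
\[
\begin{aligned}
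-\int_0^\rho f_0\psi'r^{n+k}\dif r={}&(n+k)\int_0^\rho f_0\psi\,r^{n+k-1}\dif r-f_0(\rho-)\psi(\rho)\rho^{n+k}\\
&+\sum_i[f_0]_i\,\psi(r_i)r_i^{n+k}.
\end{aligned}
\]
The last sum is at most $\Lambda t\rho^k\sum_ir_i^n$ in absolute value. In the other three terms we replace $f_0$ by $f$. Since $\psi\leqslant t$ and $\int_0^\rho|\psi'|\leqslant t$, this costs at most $C\omega(\diam S_t)\,t\rho^{n+k}$. The limit $f(\rho-)$ along the ray exists by uniform continuity on cells.

Multiply by $q(\vartheta)$ and integrate over the sphere. Using $q(\vartheta)\rho^k\leqslant\bar q$, \eqref{eq:crossings} and \eqref{eq:comparable}, we obtain \eqref{eq:radial} with
\[
P_q(t):=\int_{\mathbb S^{n-1}}q(\rho\vartheta)f(\rho-)\psi(\rho)\rho^n\dif\vartheta .\qedhere
\]
\end{proof}

\subsection{The dissipation}

Write $y=T(x)$ and $U=D^2u(x)$, and let $\langle\cdot,\cdot\rangle_U$ be the inner product defined by $U$. By \eqref{eq:inverse},
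\begin{equation}\label{eq:Z}
Z(x):=Q(x)+Q^*(y)-2\varphi(x)=|x-U^{-1}y|_U^2\geqslant0\quad\text{a.e.}
\end{equation}
The \textbf{dissipation} is
\[
\cD(t):=\frac1{I(t)}\Big(\int_{D_t}Z\dif\mu+P_1(t)+P_1^*(t)\Big)\geqslant0 .
\]
It is unchanged when the source and target are exchanged.

\begin{proposition}\label{prop:mono}
For almost every $t\in(0,1)$,
\begin{equation}\label{eq:mono}
4t\,(\log\chi)'=-\cD+O(\cE).
\end{equation}
\end{proposition}

\begin{proof}
Add \eqref{eq:radial} for $q=1$ to its target version, and pull the target integral back by $T$. By \eqref{eq:Z},
\[
\int_{D_t}(4\varphi+Z)\dif\mu=2nI-P_1-P_1^*+O(I\cE).
\]
By \eqref{eq:Iprime}, this reads $4tI'-(2n+4)I=-I\cD+O(I\cE)$. Now divide by $I$.
\end{proof}

\section{Step 2 for the section estimates: second moments}\label{sec:step2}

Formula \eqref{eq:mono} concerns the volume of a section. The quadratic weights give information about its shape.

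\begin{proposition}\label{prop:shape}
For $0<t\leqslant1$,
\begin{equation}\label{eq:shape}
\diam S_t+\diam S_t^*\leqslant C\sqrt t\,\exp\Big(C\int_t^1\big(\sqrt{\cD}+\cD+\cE\big)\frac{\mathrm ds}s\Big).
\end{equation}
\end{proposition}

\begin{proof}
Let $q=(a\cdot x)^2$ with $|a|=1$. By \eqref{eq:radial} and \eqref{eq:Iprime},
\begin{equation}\label{eq:moment}
2tI_q'-(n+4)I_q=-\int_{D_t}q\,(Q-\varphi)\dif\mu-P_q+O(\bar q\,I\cE).
\end{equation}
Since $Q-\varphi=\langle x,x-U^{-1}y\rangle_U$, the Cauchy--Schwarz inequality gives
\[
|Q-\varphi|^2\leqslant QZ\leqslant(\varphi+|Q-\varphi|)Z .
\]
Thus $|Q-\varphi|\leqslant Z+\sqrt{\varphi Z}$. By \eqref{eq:comparable},
\[
\int_{D_t}|Q-\varphi|\dif\mu\leqslant I\cD+\big(t\mu(D_t)\,I\cD\big)^{1/2}\leqslant CI\big(\cD+\sqrt{\cD}\big).
\]
Moreover $P_q\leqslant\bar q\,I\cD$. Divide \eqref{eq:moment} by $2I_q\approx\bar q\,I$ and subtract one quarter of \eqref{eq:mono}. We find
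\[
\Big|t\,\frac{\mathrm d}{\mathrm dt}\log\frac{I_q}{tI}\Big|\leqslant C\big(\sqrt{\cD}+\cD+\cE\big).
\]
The ratio $I_q/(tI)$ is comparable to $t^{-1}\sup_{S_t}(a\cdot x)^2$, and it is at most $R^2$ at $t=1$. Integrating and taking the supremum over $a$ bounds $\diam S_t$. The target is treated in the same way.
\end{proof}

\section{Step 3 for the section estimates: the interface terms}\label{sec:step3}

\subsection{The flux at one scale}

The bending of the interfaces, relative to the sections, is measured by
\[
\kappa(t):=\varepsilon\,\frac{(\diam S_t)^{n+\alpha}}{|S_t|}+\varepsilon\,\frac{(\diam S_t^*)^{n+\alpha}}{|S_t^*|}.
\]
For hyperplanes, $\kappa\equiv0$. Given $\Gamma=\{F=0\}$, put $a=DF(0)$ and
\[
j_\Gamma(t):=\begin{cases}|F(0)|/W_a(t)&\text{if }|F(0)|\leqslant2W_a(t),\\0&\text{otherwise.}\end{cases}
\]

\begin{lemma}\label{lem:flux}
There is $\kappa_0=\kappa_0(n)>0$ such that $J_\Gamma(t)\leqslant C\big(j_\Gamma(t)+\kappa(t)\big)$ whenever $\kappa(t)\leqslant\kappa_0$.
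\end{lemma}

\begin{proof}
Write $S=S_t$, $d=\diam S$ and $W=W_a(t)$. Since $|a|\geqslant1$, we have $|S|\leqslant C(n)Wd^{n-1}$. For small $\kappa_0$ it follows that
\begin{equation}\label{eq:bend}
\varepsilon d^{1+\alpha}\leqslant C(n)\kappa W\leqslant W/4 .
\end{equation}
Choose $\xi\in S-S$ with $a\cdot\xi\geqslant3W/4$. By \eqref{eq:bend}, $DF\cdot\xi\geqslant W/2$ on $S$. Therefore every line parallel to $\xi$ meets $\Gamma\cap S$ at most once.

Let $\pi$ be the orthogonal projection onto $\xi^\perp$. The Steiner symmetral of $S$ contains a double cone with base $\pi S$ and total height $|\xi|$, so $|\xi|\,\cH^{n-1}(\pi S)\leqslant n|S|$. The area formula now gives
\begin{equation}\label{eq:area}
\frac W2\int_{\Gamma\cap S}\frac{\mathrm d\cH^{n-1}}{|DF|}\leqslant\int_{\Gamma\cap S}|\xi\cdot\nu|\dif\cH^{n-1}\leqslant n|S| .
\end{equation}
For $x\in\Gamma\cap S$ we have $F(0)=-\int_0^1x\cdot DF(sx)\dif s$. This has two consequences:
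\[
|F(0)|\leqslant|a\cdot x|+\varepsilon d^{1+\alpha}\leqslant2W,\qquad
|x\cdot DF(x)|\leqslant|F(0)|+\varepsilon d^{1+\alpha}.
\]
Thus $|x\cdot DF|\leqslant(j_\Gamma+C\kappa)W$ on $\Gamma\cap S$. Together with \eqref{eq:area}, this proves the lemma.
\end{proof}

\subsection{Summation over scales}

From now on we also use the variable $\tau=\log(1/t)$. In integrals with respect to $\tau$, functions of $t$ are evaluated at $t=e^{-\tau}$. With the constants of Lemma~\ref{lem:sections}(iv), define
\[
\Sigma(L):=1+\int_0^L\omega(Ce^{-\delta\tau})\dif\tau .
\]
Then $\Sigma(L)\leqslant C(1+L)$, and $\Sigma(L)=o(L)$ as $L\to\infty$. Under the Dini condition, $\Sigma$ is bounded.

\begin{proposition}\label{prop:sum}
Let $L\geqslant0$, and suppose that
\begin{equation}\label{eq:hyp}
\kappa(e^{-\tau})\leqslant\kappa_0e^{-\alpha\tau/4}\quad\text{for }0\leqslant\tau\leqslant L .
\end{equation}
Then
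\[
\int_0^L(\cD+\cE)\dif\tau\leqslant C\Sigma(L),\qquad\chi(e^{-L})\geqslant e^{-C\Sigma(L)} .
\]
\end{proposition}

\begin{proof}
\noindent\textbf{Step 1: Reduction to the error term.}
Put $E(\tau):=1+\int_0^\tau\cE\dif\tau'$, which is continuous and nondecreasing. Integration of \eqref{eq:mono} gives
\[
\log\chi(e^{-\tau})=\log\chi(1)+\frac14\int_0^\tau\cD\dif\tau'+O(E(\tau)).
\]
Since $\chi\leqslant C$ and $\chi(1)\geqslant c$, there is a constant $C_1$ such that
\begin{equation}\label{eq:byE}
\int_0^\tau\cD\dif\tau'\leqslant C_1E(\tau),\qquad\chi(e^{-\tau})^{-2}\leqslant e^{C_1E(\tau)} .
\end{equation}
It remains to prove $E(L)\leqslant C\Sigma(L)$. By Lemma~\ref{lem:flux} and \eqref{eq:hyp},
\begin{equation}\label{eq:Esum}
E(\tau)\leqslant C\Sigma(L)+C\sum_\Gamma\int_0^\tau j_\Gamma\dif\tau'\quad\text{for }\tau\leqslant L .
\end{equation}

\noindent\textbf{Step 2: One interface.}
Discard the interfaces for which $j_\Gamma$ vanishes on $(0,1]$. For any other interface $F(0)\ne0$, and Lemma~\ref{lem:sections}(iv) shows that
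\[
t_\Gamma:=\inf\{t\in(0,1]:|F(0)|\leqslant2W_a(t)\}>0 .
\]
Put $\tau_\Gamma=\log(1/t_\Gamma)$. Then $j_\Gamma=0$ for $\tau>\tau_\Gamma$. For $t_\Gamma<s\leqslant t$ we have $j_\Gamma(t)\leqslant2W_a(s)/W_a(t)$. Apply Lemma~\ref{lem:sections}(iii), in which $t^n|S_t|^{-2}\approx\chi(t)^{-2}$, and let $s\downarrow t_\Gamma$. By \eqref{eq:byE},
\begin{equation}\label{eq:jdecay}
j_\Gamma(e^{-\tau})\leqslant C\exp\big(C_1E(\tau)-\delta(\tau_\Gamma-\tau)\big)\quad\text{for }0\leqslant\tau<\tau_\Gamma .
\end{equation}
Let $\sigma_\Gamma$ be the least $\tau\in[0,\tau_\Gamma]$ such that
\[
2C_1E(\tau)\geqslant\delta(\tau_\Gamma-\tau).
\]
For $\tau<\sigma_\Gamma$, the right side of \eqref{eq:jdecay} is at most $Ce^{-\delta(\tau_\Gamma-\tau)/2}$. On the interval $[\sigma_\Gamma,\tau_\Gamma]$ we use $j_\Gamma\leqslant2$ and the bound $2C_1E(\sigma_\Gamma)/\delta$ for its length. Hence
\begin{equation}\label{eq:oneinterface}
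\int_0^{\sigma_\Gamma}j_\Gamma\dif\tau\leqslant C,\qquad\int_{\sigma_\Gamma}^\infty j_\Gamma\dif\tau\leqslant CE(\sigma_\Gamma).
\end{equation}

\noindent\textbf{Step 3: Induction on the interfaces.}
By \eqref{eq:Esum} and \eqref{eq:oneinterface},
\[
E(\tau)\leqslant C_2\Sigma(L)+C_2\sum_{\Gamma:\ \sigma_\Gamma<\tau}E(\sigma_\Gamma)\quad\text{for }\tau\leqslant L .
\]
List the numbers $\sigma_\Gamma$ that are smaller than $L$ as $\sigma_1\leqslant\dots\leqslant\sigma_m$, where $m\leqslant2N$, and put $\sigma_{m+1}=L$. Then
\[
E(\sigma_i)\leqslant C_2\Sigma(L)+C_2\sum_{l<i}E(\sigma_l).
\]
By induction, $E(\sigma_i)\leqslant C_2(1+C_2)^{i-1}\Sigma(L)$. The case $i=m+1$ is the required bound.
\end{proof}

\subsection{The section estimates}

\begin{proposition}\label{prop:final}
There is $\varepsilon_0=\varepsilon_0(n,R,\Lambda,N,\omega,\alpha)>0$ such that, if $\varepsilon\leqslant\varepsilon_0$, then for all $t=e^{-L}\leqslant1$,
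\begin{equation}\label{eq:final}
\diam S_t+\diam S_t^*\leqslant G(L)\sqrt t,\qquad G(L):=\exp\Big(C\sqrt{(1+L)\Sigma(L)}\Big).
\end{equation}
\end{proposition}

\begin{proof}
Suppose first that \eqref{eq:hyp} holds on $[0,L]$. By Proposition~\ref{prop:sum} and the Cauchy--Schwarz inequality,
\[
\int_0^L\big(\sqrt{\cD}+\cD+\cE\big)\dif\tau\leqslant C\sqrt{L\Sigma(L)}+C\Sigma(L)\leqslant C\sqrt{(1+L)\Sigma(L)} .
\]
So \eqref{eq:final} follows from Proposition~\ref{prop:shape}. After increasing the constant in $G$, Proposition~\ref{prop:sum} also gives $|S_t|,|S_t^*|\geqslant t^{n/2}/G(L)$. For hyperplanes \eqref{eq:hyp} is automatic, and the proof is complete.

For curved interfaces we verify \eqref{eq:hyp} by induction on the integer $L$. It holds for $L=0$ if $\varepsilon$ is small, since $\kappa(1)\leqslant C\varepsilon$. Suppose that it holds on $[0,L]$. Since $\log G(L)=o(L)$, the bounds just obtained give
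\[
\kappa(e^{-L})\leqslant2\varepsilon\,G(L)^{n+\alpha+1}e^{-\alpha L/2}\leqslant C_3\varepsilon\,e^{-\alpha L/4},
\]
where $C_3$ depends also on $\omega$, but not on $L$ or $\varepsilon$. By Lemma~\ref{lem:sections}(i), $\kappa(e^{-\tau})\leqslant e^n\kappa(e^{-L})$ for $L\leqslant\tau\leqslant L+1$. Thus \eqref{eq:hyp} holds on $[0,L+1]$ provided that $e^{n+1}C_3\varepsilon\leqslant\kappa_0$.
\end{proof}

\section{$W^{2,p}$ regularity of the potentials}

We now prove Theorem~\ref{thm:main}. By symmetry it is enough to consider $u$. Constants in this section may also depend on $\omega$ and on the exponents.

\subsection{The modulus of continuity}

Take two distinct points of $\Omega$ and normalize at one of them. Call the other $x$, and put $y=T(x)$ and $t=2\,x\cdot y>0$. If $t>1$, then $|x|\geqslant1/(2R)$, and so $|y|\leqslant2R^2|x|$.

If $t=e^{-L}\leqslant1$, then $x\in S_t$ and $y\in S_t^*$. By \eqref{eq:final},
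\[
|y|^2\leqslant G(L)^2\,t\leqslant2G(L)^2|x||y| .
\]
Lemma~\ref{lem:sections}(iv) gives $|x|\leqslant Ct^\delta$, so $L\leqslant C+C\big|\log|x|\big|$. Since $G$ is nondecreasing, in both cases
\[
|y|\leqslant C\,G\big(C+C\big|\log|x|\big|\big)^2\,|x| .
\]
As $\log G(L)=o(L)$, this gives $[Du]_{C^{0,\theta}}\leqslant C$ for every $\theta<1$. Under the Dini condition $\log G(L)\leqslant C\sqrt{1+L}$, which gives (b). Both estimates extend to $\overline\Omega$ by continuity.

\subsection{Integrability of the Hessian}

We use the following form of Caffarelli's estimate \cite{C90}. For each $p<\infty$ there is $\epsilon_p=\epsilon_p(n)>0$ with this property. Let $B_1\subset S\subset B_n$ be convex, and let $w$ be a convex function with $w=0$ on $\partial S$ and $\min_Sw=-1$. If $m\leqslant\det D^2w\leqslant(1+\epsilon_p)m$ in the Alexandrov sense for some constant $m>0$, then
\begin{equation}\label{eq:Caff}
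\int_{\{w<-1/2\}}|D^2w|^p\leqslant C(n,p).
\end{equation}
We combine it with a covering argument of the kind used by Savin \cite{Sa}.

Let $\mathcal I$ and $\mathcal I^*$ be the unions of the source and target interfaces, and set
\[
\varrho(x):=\min\big\{1,\ \dist(x,\partial\Omega\cup\mathcal I),\ \dist(T(x),\mathcal I^*)\big\}.
\]
Reduce $\varepsilon_0$ so that $\varepsilon_0(R+2)^\alpha\leqslant1/2$. Within distance $1$ of its domain, each interface then lies in a Lipschitz graph with a universal constant. Since $T$ changes volumes by a factor at most $\Lambda^2$,
\begin{equation}\label{eq:layer}
|\{x\in\Omega:\varrho(x)<r\}|\leqslant Cr\quad\text{for all }r>0 .
\end{equation}

Put $\eta=1/(8(n+2p))$. Let $r=2^{-l}$ with $l\geqslant0$, and normalize at a point $x_0$ of
\[
X_l:=\{x\in\Omega:r\leqslant\varrho(x)<2r\}.
\]
By \eqref{eq:final} and the H\"older estimate for $T$, we have $\diam S_t+\diam T(S_t)\leqslant Ct^{1/4}$ for $t\leqslant1$. Take $t=c_1r^4$, with $c_1$ so small that these diameters are less than $r/2$. Then $S_t\Subset\Omega$ and $S_t\subset\{\varrho<3r\}$, and each of the connected sets $S_t$ and $T(S_t)$ lies in a single cell. Reducing $c_1$ in terms of $\omega$ and $p$, we may also assume that the supremum of $f/(g\circ T)$ on $S_t$ is at most $1+\epsilon_p$ times its infimum.

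The $C^{1,\theta}$ estimate, with $\theta$ close to $1$, shows that $S_{t/2}$ contains the ball $B_b(x_0)$ of radius $b=ct^{1/2+\eta}$. The linear part of the affine map normalizing $S_t$ therefore has norm at most $n/b$. Apply \eqref{eq:Caff} to $(u-t)/t$ in the normalized coordinates and scale back:
\[
\int_{B_b(x_0)}|D^2u|^p\leqslant C|S_t|\Big(\frac t{b^2}\Big)^p\leqslant Cb^nt^{-\eta(n+2p)}\leqslant Cb^nr^{-1/2}.
\]

Choose a maximal $b$-separated subset of $X_l$. The balls of radius $b$ about its points cover $X_l$. The balls of radius $b/2$ are disjoint and lie in $\{\varrho<3r\}$, so by \eqref{eq:layer} there are at most $Crb^{-n}$ of them. Hence
\[
\int_{X_l}|D^2u|^p\leqslant C2^{-l/2}.
\]
The sets $X_l$ cover $\Omega$ up to a null set, and $u\in W^{2,1}_{\mathrm{loc}}(\Omega)$. Summing over $l$ completes the proof of Theorem~\ref{thm:main}. \qed

\subsection{The interior estimate}

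\begin{theorem}\label{thm:interior}
Let $B_1\subset\Omega\subset B_n$ be convex, and let $u$ be the convex Alexandrov solution of $\det D^2u=f$ in $\Omega$ with $u=0$ on $\partial\Omega$. Assume that $\Lambda^{-1}\leqslant f\leqslant\Lambda$, and that $f$ is piecewise continuous with modulus $\omega$ with respect to $N$ hyperplanes. Then for every $p<\infty$ and $\Omega'\Subset\Omega$,
\[
\|u\|_{W^{2,p}(\Omega')}\leqslant C\big(n,\Lambda,N,\omega,p,\dist(\Omega',\partial\Omega)\big).
\]
\end{theorem}

\begin{proof}
We use the standard interior theory; see \cite[Chapter 4]{Fi}. The solution is strictly convex and locally $C^{1,\delta}$. Its gradient is a homeomorphism onto an open set $\Omega^*$ and sends $f\dif x$ to Lebesgue measure there. Let $v$ be the Legendre transform of $u$.

Fix a convex $\Omega''$ with $\Omega'\Subset\Omega''\Subset\Omega$. There is a controlled $t_0>0$ such that, for base points in $\Omega''$ and $s\leqslant t\leqslant t_0$, the sets $S_t$ and $S_t^*$ are convex, uniformly bounded, and compactly contained in $\Omega$ and $\Omega^*$. They also satisfy
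\[
|S_t|\approx|S_t^*|\approx t^{n/2},\qquad S_s\subset C(s/t)^\delta S_t,\qquad S_s^*\subset C(s/t)^\delta S_t^* .
\]
Thus Lemma~\ref{lem:sections} holds with $t_0$ in place of $1$. Sections~\ref{sec:step1}--\ref{sec:step3} use the convexity of the domains only through this lemma and the convexity of the sections. They therefore give \eqref{eq:final} for $t=t_0e^{-L}$. Since $Du$ is bounded on $\Omega''$, the two preceding subsections give the $C^{1,\theta}$ estimate on $\Omega''$, and then the $W^{2,p}$ estimate on $\Omega'$.
\end{proof}

\section{Two examples}\label{sec:examples}

\subsection{A checkerboard}

\begin{proposition}
Let $\Omega=\Omega^*=(-1,1)^2$, $g=1$ and $f=1+\gamma\sgn(x_1x_2)$, where $0<\gamma<1$. Then $T$ is not Lipschitz in any neighborhood of the origin.
\end{proposition}

\begin{proof}
Take the origin as base point. Both interfaces pass through it and $\omega=0$, so $\cE\equiv0$. By \eqref{eq:byE}, $\int_0^1\cD\dif t/t<\infty$.

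Suppose that $T$ is Lipschitz near $0$, and allow constants to depend on $\gamma$ and on the Lipschitz bound. By \eqref{eq:MA}, $U=D^2u$ and its inverse are bounded near $0$. Hence $\varphi\approx|x|^2\approx|y|^2$ there, and $I\approx t^2$ for small $t$. Integration by parts gives
\[
\int_{D_t}x_1\,\partial_2\varphi\dif\mu=2\gamma\int_{-1}^1|x_1|\,\big(t-\varphi(x_1,0)\big)_+\dif x_1\geqslant ct^2,
\qquad\int_{D_t^*}y_2\,\partial_1\varphi^*\dif y=0 .
\]
We have $D\varphi=y+Ux$ and $D\varphi^*(y)=x+U^{-1}y$. After pulling back by $T$, the difference of the two integrands is
\[
x_1(Ux-y)_2+y_2(x-U^{-1}y)_1=O\big(\sqrt{tZ}\big).
\]
Therefore $ct^2\leqslant C\big(t\mu(D_t)\,I\cD\big)^{1/2}\leqslant Ct^2\sqrt{\cD}$. So $\cD(t)\geqslant c$ for all small $t$, a contradiction.
\end{proof}

\subsection{Two parabolas}

The next example uses the anisotropic scaling of Wang's examples \cite{Wa}, arranged so that the density takes only two values.

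\begin{proposition}
There are bounded convex planar domains, a source density that is piecewise constant with respect to the two interfaces $\{x_2=\pm x_1^2\}$, and a constant target density, for which $u\notin W^{2,3}(\Omega)$ and $u\notin C^{1,\theta}(\Omega)$ for every $\theta>1/2$.
\end{proposition}

\begin{proof}
Define
\[
u(x):=\begin{cases}|x_1|^3+\dfrac{x_2^2}{|x_1|}&\text{if }|x_2|<x_1^2,\\[3mm]
2\Big(\dfrac{x_1^2+2|x_2|}3\Big)^{3/2}&\text{if }|x_2|\geqslant x_1^2.\end{cases}
\]
On $\{|x_2|=x_1^2\}$ both expressions have value $2|x_1|^3$ and gradient $(2x_1|x_1|,\,2|x_1|\sgn x_2)$, and the gradient tends to zero at the origin. Thus $u\in C^1(\R^2)$. In the two open regions $u_{22}>0$, and $\det D^2u$ equals $12$ and $4/3$, respectively. It follows that $u$ is strictly convex and that $Du$ is a homeomorphism of $\R^2$. Let
\[
\Omega=\{|x_1|<1,\ x_1^2+2|x_2|<3\},\qquad\Omega^*=\{|y_2|<2,\ |y_1|+y_2^2/4<3\}.
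\]
Both sets are convex. For $|s|\leqslant1$,
\[
Du(\pm1,s)=\big(\pm(3-s^2),\,2s\big),\qquad Du\big(s,\pm\tfrac12(3-s^2)\big)=(2s,\pm2).
\]
So $Du$ maps $\partial\Omega$ onto $\partial\Omega^*$, and it is the optimal map from $f=\det D^2u$ on $\Omega$ to $g=1$ on $\Omega^*$.

The function $u(0,x_2)$ is a positive multiple of $|x_2|^{3/2}$, which excludes $\theta>1/2$. Also $u_{22}=2/|x_1|$ on $\{|x_2|<x_1^2\}$, and this function is not in $L^3$ near the origin.
\end{proof}

\begin{thebibliography}{CLW26}

\bibitem[Br]{Br} Y. Brenier, \emph{Polar factorization and monotone rearrangement of vector-valued functions}, Comm. Pure Appl. Math. 44 (1991).

\bibitem[C90]{C90} L. Caffarelli, \emph{Interior $W^{2,p}$ estimates for solutions of the Monge--Amp\`ere equation}, Ann. of Math. 131 (1990).

\bibitem[C92a]{C92a} L. Caffarelli, \emph{The regularity of mappings with a convex potential}, J. Amer. Math. Soc. 5 (1992).

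\bibitem[C92b]{C92b} L. Caffarelli, \emph{Boundary regularity of maps with convex potentials}, Comm. Pure Appl. Math. 45 (1992).

\bibitem[C96]{C96} L. Caffarelli, \emph{Boundary regularity of maps with convex potentials II}, Ann. of Math. 144 (1996).

\bibitem[CLW21]{CLW21} S. Chen, J. Liu, X.-J. Wang, \emph{Global regularity for the Monge--Amp\`ere equation with natural boundary condition}, Ann. of Math. 194 (2021).

\bibitem[CLW26]{CLW26} S. Chen, Y. Li, X. Wang, \emph{Global $W^{2,p}$ regularity in optimal transport}, arXiv:2607.24666.

\bibitem[CT]{CT} T. Collins, F. Tong, \emph{Boundary regularity of optimal transport maps on convex domains}, Acta Math., to appear; arXiv:2507.05395.

\bibitem[DF]{DF} G. De Philippis, A. Figalli, \emph{$W^{2,1}$ regularity for solutions of the Monge--Amp\`ere equation}, Invent. Math. 192 (2013).

\bibitem[DFS]{DFS} G. De Philippis, A. Figalli, O. Savin, \emph{A note on interior $W^{2,1+\varepsilon}$ estimates for the Monge--Amp\`ere equation}, Math. Ann. 357 (2013).

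\bibitem[Fi]{Fi} A. Figalli, \emph{The Monge--Amp\`ere Equation and Its Applications}, European Mathematical Society, 2017.

\bibitem[Hu]{Hu} Q. Huang, \emph{Sharp regularity results on second derivatives of solutions to the Monge--Amp\`ere equation with VMO type data}, Comm. Pure Appl. Math. 62 (2009).

\bibitem[JS]{JS} Y. Jhaveri, O. Savin, \emph{On the regularity of optimal transports between degenerate densities}, Arch. Ration. Mech. Anal. 245 (2022).

\bibitem[Ke]{Ke} R. B. Kellogg, \emph{On the Poisson equation with intersecting interfaces}, Applicable Anal. 4 (1974/75).

\bibitem[KMW]{KMW} Y.-H. Kim, R. McCann, M. Warren, \emph{Pseudo-Riemannian geometry calibrates optimal transportation}, Math. Res. Lett. 17 (2010).

\bibitem[LV]{LV} Y. Y. Li, M. Vogelius, \emph{Gradient estimates for solutions to divergence form elliptic equations with discontinuous coefficients}, Arch. Ration. Mech. Anal. 153 (2000).

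\bibitem[LYYZ]{LYYZ} X. Lu, J. Yan, B. Yu, Y. Zhou, \emph{Sharp Hessian integrability for the planar Monge--Amp\`ere equation}, arXiv:2610.21956.

\bibitem[MS]{MS} C. Mooney, A. Sen, \emph{Regularity theory for the equation $\det(D^2u)=f(u)$ in two dimensions}, arXiv:2611.06978.

\bibitem[Sa]{Sa} O. Savin, \emph{Global $W^{2,p}$ estimates for the Monge--Amp\`ere equation}, Proc. Amer. Math. Soc. 141 (2013).

\bibitem[SYa]{SY} O. Savin, H. Yu, \emph{Regularity of optimal transport between planar convex domains}, Duke Math. J. 169 (2020).

\bibitem[SYb]{SY2} O. Savin, H. Yu, \emph{Global $W^{2,1+\varepsilon}$ estimates for Monge--Amp\`ere equation with natural boundary condition}, arXiv:1811.12531.

\bibitem[Sc]{Sc} T. Schmidt, \emph{$W^{2,1+\varepsilon}$ estimates for the Monge--Amp\`ere equation}, Adv. Math. 240 (2013).

\bibitem[Sh]{Sharp} \emph{Sharp interior $W^{2,p}$ estimates for the Monge--Amp\`ere equation}, preprint, arXiv:2612.21887.

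\bibitem[Wa]{Wa} X.-J. Wang, \emph{Some counterexamples to the regularity of Monge--Amp\`ere equations}, Proc. Amer. Math. Soc. 123 (1995).

\bibitem[Yu]{Yu} Y. Yuan, \emph{A monotonicity approach to Pogorelov's Hessian estimates for Monge--Amp\`ere equation}, Math. Eng. 5 (2023).

\end{thebibliography}

\end{document}
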